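\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\ee}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\p}{\partial}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\gi}{g^{\rm in}}
\newcommand{\go}{g^{\rm out}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\les}{\lesssim}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{rem}{Remark}[section]

\title{The magnetostrophic limit of the rotating magnetohydrodynamic system in the whole space: strong fields and radiated columns}
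\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the rotating magnetohydrodynamic (MHD) system in $\R^3$ when the magnetic field has size $\ee^{-1/2}$, where $\ee$ is the Rossby number. This is the regime of order-one Elsasser number, in which the Lorentz force balances the Coriolis force. For smooth ill-prepared data, with any Elsasser number, we prove existence on a time interval independent of $\ee$. For small Elsasser number the solutions are global.

We identify the limit, prove that it has unique solutions, and prove convergence during their whole lifespan. The limit couples Taylor's magnetostrophic equations with nonlinear columns of height $1/\ee$, and Taylor's constraint is replaced by a transmission condition. The main tool is a local smoothing estimate derived from a weighted helicity.
\end{abstract}
\textbf{MSC: }35B40, 35Q35, 76U05, 76W05\\
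\textbf{Keywords: }Magnetohydrodynamics, rotating fluids, magnetostrophic approximation, local smoothing, Strichartz estimates.

\section{Introduction}

\subsection{The rotating MHD system}

A viscous conducting fluid in fast rotation around $e_3$ is governed by
\begin{equation}\tag{$MHD_\ee$}\label{MHD}
\begin{cases}
\p_t u-\nu\D u+\frac1\ee u\wedge e_3+u\cdot\n u-b\cdot\n b=-\n p,\\
\p_t b-\nu'\D b+u\cdot\n b-b\cdot\n u=0,\qquad \dv u=\dv b=0.
\end{cases}
\end{equation}
Here $x=(x_h,x_3)\in\R^3$, $\ee\in\,]0,1]$ is the Rossby number, and $\nu,\nu'>0$ are fixed.

For $b=0$, the limit $\ee\to0$ was described by Chemin, Desjardins, Gallagher and Grenier \cite{CDGG} by means of Strichartz estimates. With a magnetic field, global strong solutions for small $\ee$ were constructed by Ahn, Kim and Lee \cite{AKL}, Kim \cite{Kim}, and Takada and Yoneda \cite{TY}; see also \cite{FL}. The first two works allow the data to grow like $\ee^{-\gamma}$ for certain $\gamma<\frac12$. Charve and Ngo \cite{CN} found the limit for data with a 2D and a 3D part: the 3D velocity disperses, and the 3D magnetic field solves a linear equation driven by the 2D flow. Their strong solutions allow a 3D field of size $|\ln\ee|^{1/4}$, which Charve \cite{Ch} raised to $|\ln\ee|^{1/2}$. In all these results the 3D magnetic field does not act on the limit flow.

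\subsection{Strong magnetic fields}

The ratio of the Lorentz force to the Coriolis force is measured by the Elsasser number $\ee|b|^2/\nu'$. It tends to zero in the works above, whereas it is of order one in the Earth's core \cite{DDG,GGV}. To reach this regime we set $B=\ee^{1/2}b$ and obtain, with a rescaled pressure,
\begin{equation}\tag{$S_\ee$}\label{S}
\begin{cases}
\ee(\p_t u+u\cdot\n u-\nu\D u)+u\wedge e_3+\n p=F\overset{def}{=}B\cdot\n B,\\
\p_t B-\nu'\D B=B\cdot\n u-u\cdot\n B,\qquad \dv u=\dv B=0.
\end{cases}
\end{equation}
The curl of the first equation is
\begin{equation}\label{vort}
\p_3u=\curl F-\ee\curl(\p_tu+u\cdot\n u-\nu\D u).
\end{equation}
Setting $\ee=0$ gives the magnetostrophic system of J.~B.~Taylor \cite{Tay}, a basic model of the geodynamo. In a periodic domain it can only be solved under \emph{Taylor's constraint} $\int\curl F\,dx_3=0$.

This limit raises two difficulties. The penalized term is nonlinear. Moreover $u$ costs two horizontal derivatives of $B$, so the induction equation becomes quasilinear of third order, and for large $B$ its second order part is not dominated by the diffusion. Gallagher and G\'erard-Varet \cite{GGV} stated the justification of the magnetostrophic approximation as a long term goal, and proved well-posedness for a class of linearizations on the torus. We solve the nonlinear problem in $\R^3$, where the limit turns out to be richer than Taylor's system.

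\subsection{Statement of the results}

We fix an integer $s\ge30$, $k=s-9$, and $\sigma\in\,]0,\frac12]$. We write $\delta_\ell f=f(\cdot+\ell e_3)-f$ and measure the data by
$$
\|(u_0,B_0)\|_\ee=\|B_0\|_{H^s}+\sqrt\ee\,\|u_0\|_{H^s}+\sup_{\ell\neq0}\sqrt\ee\,|\ee\ell|^{-\sigma}\|\delta_\ell u_0\|_{L^2}.
$$
A bound on this norm allows $b_0=\ee^{-1/2}B_0$ and $u_0=\ee^{\sigma-1/2}v_0$ for arbitrary divergence-free $B_0,v_0\in H^s$. It also allows columnar velocities, which depend on $(x_h,\ee x_3)$.

\subsubsection{Uniform existence}

\begin{thm}\label{ThEx}
For every $M>0$ there exist $T_M,\ee_M,K_M>0$ with the following property. If $\ee\le\ee_M$ and the divergence-free data satisfy $\|(u_0,B_0)\|_\ee\le M$, then the strong solution of \eqref{S} exists on $[0,T_M]$ and
$$
\sup_{t\le T_M}\|(u,B)(t)\|_\ee+\|\n(\sqrt\ee u,B)\|_{L^2_{T_M}H^s}+\|u\|_{L^2_{T_M}W^{k,\infty}}\le K_M.
$$
There exist $M_*,C>0$ such that for $M\le M_*$ one can take $T_M=\infty$, $\ee_M=1$ and $K_M=CM$.
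\end{thm}

\subsubsection{The limit system and the convergence}

The limit involves a field $B(t,x)$, a velocity $U(t,x)$, and a second velocity $V(t,x_h,Z)$, where $Z$ stands for $\ee x_3$. With $\curl_h=(\p_1,\p_2,0)\wedge$, it reads
\begin{equation}\tag{$L$}\label{L}
\begin{cases}
\p_tB-\nu'\D B=B\cdot\n U-U\cdot\n B,\qquad \dv B=0,\qquad \dv_hV_h=0,\\[1mm]
\displaystyle U(t,x)=V(t,x_h,0^-)+\int_{-\infty}^{x_3}\curl(B\cdot\n B)(t,x_h,y)\,dy,\\[2mm]
\displaystyle\curl_h\big(\p_tV+V_h\cdot\n_hV-\nu\D_hV\big)+\p_ZV=\delta_{Z=0}\int_\R\curl(B\cdot\n B)\,dx_3.
\end{cases}
\end{equation}
The last equation gives a meaning to the traces $V(t,x_h,0^\pm)$; see Section \ref{SecStudy}.

\begin{defi}
A pair $(B_0,V_0)$ is \emph{admissible} if $\dv B_0=\dv_hV_{0,h}=0$ and
$$
\|(B_0,V_0)\|_0\overset{def}{=}\|B_0\|_{H^s}+\|\la D_h\ra^sV_0\|_{L^2}+\sup_{\ell\ne0}|\ell|^{-\sigma}\|\delta_\ell V_0\|_{L^2}<\infty.
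$$
A distributional solution of \eqref{L} is \emph{regular} on $[0,T]$ if $(B,V)$ is weakly continuous in $L^2$, $\|(B,V)(t)\|_0$ is bounded, $\|(\n B,\n_hV)\|$ is finite in the sense that
$$
\|\n B\|_{L^2_TH^s}+\|\la D_h\ra^s\n_hV\|_{L^2_TL^2}+\sup_{\ell\neq0}|\ell|^{-\sigma}\|\n_h\delta_\ell V\|_{L^2_TL^2}<\infty,
$$
and $U\in L^2_TW^{k,\infty}$, $(V,\n_hV)\in L^2_TL^\infty$.
\end{defi}

\begin{thm}\label{ThLim}
For any admissible $(B_0,V_0)$, System \eqref{L} has a unique maximal solution on an interval $[0,T^*[$, $T^*>0$, which is regular on $[0,T]$ for all $T<T^*$. It satisfies
\begin{equation}\label{energy}
\|(B,V)(t)\|_{L^2}^2+2\int_0^t\big(\nu'\|\n B\|_{L^2}^2+\nu\|\n_hV\|_{L^2}^2\big)dt'=\|(B_0,V_0)\|_{L^2}^2.
\end{equation}
If $\|(B_0,V_0)\|_0$ is small enough, then $T^*=\infty$.
\end{thm}

To a velocity $u_\ee$ we associate $V_\ee(t,x_h,Z)=u_\ee(t,x_h,Z/\ee)$, so that $\|V_\ee\|_{L^2}=\sqrt\ee\|u_\ee\|_{L^2}$.

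\begin{thm}\label{ThCV}
Let $(u_\ee,B_\ee)$ solve \eqref{S} with $\|(u_\ee,B_\ee)(0)\|_\ee\le M$, where $M$ is arbitrary. Assume that $(B_\ee,V_\ee)(0)\to(B_0,V_0)$ in $L^2$, and let $(B,U,V)$ be given by Theorem \ref{ThLim}. Then for every $T<T^*$ the strong solution $(u_\ee,B_\ee)$ exists on $[0,T]$ for small $\ee$, and
$$
B_\ee\to B\ \text{ in }\mathcal C([0,T];H^{s-1}),\qquad V_\ee\to V\ \text{ in }\mathcal C([0,T];L^2),\qquad u_\ee\overset{*}{\rightharpoonup}U\ \text{ in }L^2_TW^{k,\infty}.
$$
\end{thm}

As a consequence, $\ee^{-1/2}$ is exactly the size at which the magnetic field stops being passive.

\begin{cor}\label{Cor}
\begin{enumerate}
\item If $\|(u_0,\sqrt\ee b_0)\|_\ee\le M\le M_*$, the solution of \eqref{MHD} satisfies $\|b-e^{\nu't\D}b_0\|_{L^\infty(\R_+;L^2)}\le CM\|b_0\|_{L^2}$.
\item Let $u_0=0$ and $b_0=\ee^{-1/2}B_0$, where $B_0\in H^s$ is divergence-free and violates Taylor's constraint. Then for every $T\in\,]0,T^*[$,
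$$
\lim_{\ee\to0}\sqrt\ee\,\|u_\ee\|_{L^\infty_TL^2}>0\qquad\text{and}\qquad\lim_{\ee\to0}\sqrt\ee\,\|b_\ee-e^{\nu't\D}b_0\|_{L^\infty_TL^2}>0.
$$
\end{enumerate}
\end{cor}

\begin{rem}
\begin{enumerate}
\item We assume no smallness, no nondegeneracy of $B_0$, no Taylor constraint and no preparation of the velocity in Theorem \ref{ThCV}. To our knowledge no limit was known in $\R^3$ at this field strength.
\item The results do not contain those of \cite{CN,Ch}. We ask for much more regularity (the value of $s$ is not optimized), we give no rate, and the data have no part independent of $x_3$. The bounds depend on $\nu>0$. We do not know whether $T^*=\infty$ for large data.
\end{enumerate}
\end{rem}

\subsection{Outline of the article}

Section 2 derives \eqref{L} formally, introduces a weighted helicity, and proves uniqueness for \eqref{L}. Section 3 proves Theorem \ref{ThEx}, and Section 4 proves the other statements. The dispersive estimates are in the appendix.

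Several ideas come from earlier work. That inertial waves of opposite helicities travel in opposite directions along $e_3$ is classical in physics; see Davidson and Ranjan \cite{DR}. Gaining derivatives from a monotone weight goes back to Kato \cite{Kato}, and local smoothing was used for electron MHD by Jeong and Oh \cite{JO}. Controlling the second order terms by the third order ones is also the strategy of \cite{GGV}, where it is done by a normal form. Here the weighted helicity is applied to the coupled system, with a weight built from the solution. This is what removes all smallness conditions.

We write $\la\cdot,\cdot\ra$ for the $L^2$ product and $\bP$ for the Leray projector, and Fourier transforms are unitary. Unless stated otherwise, the constants in $\les$ depend only on $\nu,\nu',s,\sigma$. Standard product and interpolation inequalities can be found in \cite{BCD}.

\section{The limit system}

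\subsection{A candidate for the limit}

This subsection is formal. For bounded $x_3$, \eqref{vort} gives $\p_3U=\curl F$. So $U$ has limits as $x_3\to\pm\infty$, which differ by $\int\curl F\,dx_3$. If Taylor's constraint fails, the fluid must therefore move far away from the magnetic field.

Inertia and viscosity reappear at distance $1/\ee$. Dividing \eqref{vort} by $\ee$ and setting $Z=\ee x_3$ leads to the last equation of \eqref{L}. Matching $U|_{x_3=\pm\infty}$ with $V|_{Z=0^\pm}$ gives the second one. For $Z\neq0$, writing $V=(\n_h^\perp\psi,V_3)$, we get
$$
(\p_t+V_h\cdot\n_h-\nu\D_h)\D_h\psi+\p_ZV_3=0,\qquad(\p_t+V_h\cdot\n_h-\nu\D_h)V_3-\p_Z\psi=0.
$$
These are the reduced equations of Julien, Knobloch and Werne \cite{JKW} without buoyancy. Their nonlinearity can send waves back to $Z=0$, so the coupling in \eqref{L} acts both ways.

\subsection{A weighted helicity}

Given a field $B$ on $[0,T]$, we define
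$$
\varpi(y)=\sup_{t\le T}\sum_{1\le|\beta|\le k-1}\|\p^\beta B(t,\cdot,y)\|^2_{L^2(\R^2)},\qquad
\rho^2(x_3)=\int_\R\frac{\varpi(y)\,dy}{4+(x_3-y)^2},
$$
and then $m(x_3)=\int_{-\infty}^{x_3}\rho^2$, $\fm=\|\varpi\|_{L^1}$, and the symmetric operator
$$
\cH=m\curl+\curl\,m=2m\curl+m'e_3\wedge.
$$

\begin{lem}\label{LemW}
We have
\begin{gather}
\fm\les\|B(0)\|_{H^{k-1}}^2+\|\n B\|_{L^2_TH^{k-2}}\|\p_tB\|_{L^2_TH^{k-1}},\label{W1}\\
\|m\|_{W^{5,\infty}}\les\fm,\qquad|m''|,|m'''|\le\tfrac12\rho^2,\qquad|\p^\beta B|\les\rho\quad(1\le|\beta|\le k-3),\label{W2}\\
[\cH,B\cdot\n]=2m[\curl,B\cdot\n]-2m'B_3\curl-m''B_3\,e_3\wedge.\label{W3}
\end{gather}
For every divergence-free $w\in H^2$,
\begin{equation}\label{W4}
-\la\p_3w,\cH\curl w\ra=\int m'|\n_hw|^2-\frac12\int m'''w_3^2.
\end{equation}
\end{lem}
\textbf{Proof:} for \eqref{W1}, integrate $\p_t|\p^\beta B|^2$ in time and use the Cauchy--Schwarz inequality. The bounds on $m$ follow from the same bounds on the kernel $(4+y^2)^{-1}$. The Sobolev inequality in $\R^2\times[x_3,x_3+1]$ gives $|\p^\beta B|^2\les\int_{x_3}^{x_3+1}\varpi\les\rho^2$. Formula \eqref{W3} is a direct computation. Finally, as $\curl\curl w=-\D w$,
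$$
\la\p_3w,\cH\curl w\ra=-\la\p_3w,m\D w\ra+\la\p_3\curl w,m\curl w\ra=\int m'\Big(|\p_3w|^2-\tfrac12|\n w|^2-\tfrac12|\curl w|^2\Big).
$$
Since $|\curl w|^2=|\n w|^2-\sum_{i,j}\p_i\p_j(w_iw_j)$, we obtain \eqref{W4}. $\blacksquare$

\subsection{Study of the limit system}\label{SecStudy}

Let $T<\infty$, $f\in L^2_TW^{k,1}$ and $\la D_h\ra q\in L^2_TL^2$. Let $W$ be weakly continuous in $L^2$, with $\la D_h\ra W(0)\in L^2$ and $\dv_hW_h=0$. Assume that
\begin{equation}\label{lin}
\curl_h(\p_tW-\nu\D_hW+\dv_hq)+\p_ZW=\delta_{Z=0}\int_\R\curl f\,dx_3.
\end{equation}
Take the Fourier transform in $x_h$, with variable $\xi$. The vector $\widehat W$ is orthogonal to $(\xi,0)$. On this plane the Hermitian matrix $\mathsf C=i(\xi,0)\wedge$ has eigenvalues $\pm|\xi|$. We denote the projections on the eigenlines by an index $\pm$. For a.e. $\xi$, \eqref{lin} says that
\begin{equation}\label{transp}
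(\p_t\pm|\xi|^{-1}\p_Z+\nu|\xi|^2)W_\pm=-(\dv_hq)_\pm\qquad(Z\ne0),
\end{equation}
and that $\widehat W$ has the jump $J=\mathsf C\int\hat f\,dx_3$ at $Z=0$. Solving along characteristics shows that $W_\pm$ has one-sided traces in $L^2(0,T)$. We define the incoming and outgoing waves and their fluxes by
$$
\gi=W_+(0^-)+W_-(0^+),\qquad\go=W_+(0^+)+W_-(0^-),\qquad[g]_j^2=\int_0^T\!\!\int\frac{\la\xi\ra^{2j}}{|\xi|}|g|^2d\xi dt.
$$
We also set $v=W|_{Z=0^-}+\int_{-\infty}^{x_3}\curl f\,dy$. It is divergence-free.

\begin{lem}\label{LemFlux}
For $j=0,1$, $[\go]_j$ is finite and
\begin{equation}\label{F1}
[\gi]_j\les\|\la D_h\ra^jW(0)\|_{L^2}+\|\la D_h\ra^jq\|_{L^2_TL^2}.
\end{equation}
Moreover, with $\Phi=|\xi|^{-1}(|\go|^2-|\gi|^2)$, for a.e. $\xi$,
\begin{gather}
\frac d{dt}\|\widehat W\|^2_{L^2_Z}+2\nu|\xi|^2\|\widehat W\|_{L^2_Z}^2+2\,{\rm Re}\int\widehat{\dv_hq}\cdot\overline{\widehat W}dZ=\Phi,\label{F2}\\
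2\,{\rm Re}\int\hat f\cdot\bar{\hat v}\,dx_3=\Phi.\label{F3}
\end{gather}
\end{lem}
\textbf{Proof:} write the energy identity for \eqref{transp} on each half-line. For $W_+$ on $\{Z<0\}$ and $W_-$ on $\{Z>0\}$ the boundary term is a loss. Absorbing the source by the term $\nu|\xi|^2$ gives \eqref{F1}. Since $\go=\gi+J_+-J_-$, the flux $[\go]_j$ is finite. The sum of the four identities is \eqref{F2}.

As $\curl=\curl_h+e_3\wedge\p_3$, we have $\hat v=e_3\wedge\hat f+y$, where $\p_3y=\mathsf C\hat f$, $y\perp(\xi,0)$, and $y|_{x_3=\pm\infty}=\widehat W(0^\pm)$. The product $\hat f\cdot\overline{e_3\wedge\hat f}$ is purely imaginary, and $2\,{\rm Re}\,\hat f\cdot\bar y=|\xi|^{-2}\p_3(\mathsf Cy\cdot\bar y)$. Integrating in $x_3$ gives \eqref{F3}. $\blacksquare$

In particular $v\in L^2_TL^\infty_{x_3}L^2_{x_h}$, which justifies the use of Plancherel's formula below.

\begin{prop}\label{PropUniq}
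Regular solutions of \eqref{L} satisfy \eqref{energy} and are determined by their initial data.
\end{prop}
\textbf{Proof:} the first equation of \eqref{L} gives $\frac d{dt}\|B\|_{L^2}^2+2\nu'\|\n B\|_{L^2}^2=-2\la F,U\ra$. Apply \eqref{F2} and \eqref{F3} with $(W,q,f)=(V,V_h\otimes V,F)$ and integrate in $\xi$. The fluxes cancel, and \eqref{energy} follows.

Let $(B,U,V)$ and $(B',U',V')$ be regular solutions with the same data, and let $(b,v,W)$ be their difference. Then \eqref{lin} holds with $f=B\cdot\n b+b\cdot\n B'$ and $q=V_h\otimes W+W_h\otimes V'$, and
\begin{equation}\label{diff}
\p_tb-\nu'\D b=B\cdot\n v-v\cdot\n B+b\cdot\n U'-U'\cdot\n b,\qquad\p_3v=\curl f.
\end{equation}
We build $\rho,m,\cH$ from the pair $(B,B')$, whose time derivative is in $L^2_TH^{k-1}$. We work on $[0,\tau]$. In this proof the constants depend on the two solutions, and $o(1)$ refers to $\tau\to0$. Set
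$$
E_j=\|b\|^2_{L^\infty_\tau H^j}+\|\n b\|^2_{L^2_\tau H^j}+[\go]_j^2\quad(j=0,1),\qquad S=\|\rho v\|_{L^2_\tau L^2}.
$$

\emph{The columns.} We have $\|\la D_h\ra^jq\|_{L^2_\tau L^2}\le o(1)\|\la D_h\ra^jW\|_{L^\infty_\tau L^2}$. So \eqref{F2} and \eqref{F1} give, for small $\tau$,
\begin{equation}\label{refl}
\|\la D_h\ra^jW\|_{L^\infty_\tau L^2}\les[\go]_j,\qquad[\gi]_j\le o(1)[\go]_j.
\end{equation}

\emph{Energy.} Apply $\p\in\{1,\p_1,\p_2,\p_3\}$ to the equation for $b$, multiply by $\p b$, and add $\la\p f,\p v\ra$ to both sides. On the left, the added term is given by \eqref{F3} if $\p\ne\p_3$, while $\la\p_3f,\p_3v\ra=\la\p_3f,\curl f\ra=0$. On the right, $\la B\cdot\n\p v,\p b\ra+\la B\cdot\n\p b,\p v\ra=0$.

Every other term containing $v$ has a derivative of $B$ or $B'$ as a coefficient. By \eqref{W2} it is bounded by $C\|\rho v\|_{L^2}\|b\|_{L^2}$ if $\p=1$. Otherwise it is bounded by $C\|\rho v\|_{L^2}\|b\|_{H^2}$, after an integration by parts that removes the derivative from $v$. The terms with $U'$ contribute $o(1)E_j$. With \eqref{refl} we get $E_0\les S(\tau E_0)^{1/2}+o(1)E_0$ and $E_1\les SE_1^{1/2}+o(1)E_1$. Hence
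\begin{equation}\label{E01}
E_0\le o(1)S^2,\qquad E_1\les S^2.
\end{equation}

\emph{Helicity.} Multiply the equation for $b$ by $\cH b$. Up to errors $O(\|\rho v\|_{L^2}\|b\|_{H^1})$, \eqref{W2}, \eqref{W3} and $\p_3v=\curl f$ give
$$
\la B\cdot\n v-v\cdot\n B,\cH b\ra\simeq-\la v,\cH f\ra\simeq-\int m\,\p_3|v|^2=\|\rho v\|_{L^2}^2-m(\infty)\|W(0^+)\|^2_{L^2(\R^2)}.
$$
Since $1\le\la\xi\ra/|\xi|$, \eqref{refl} yields $\int_0^\tau\|W(0^+)\|_{L^2}^2\les(E_0E_1)^{1/2}$. Also $|\la\cH b,b\ra|\les(E_0E_1)^{1/2}$. The diffusion and the terms with $U'$ contribute $o(1)E_1$. Therefore
$$
S^2\les(E_0E_1)^{1/2}+o(1)(S^2+E_1)\le o(1)S^2,
$$
by \eqref{E01}. So $S=0$ for small $\tau$, and then $b$, $W$ and $v$ vanish on $[0,\tau]$. Restarting from the supremum of such times $\tau$ concludes the proof. $\blacksquare$

\section{Strong solutions}

\subsection{A priori estimates}

For fixed $\ee$, it is classical that \eqref{S} has a unique local solution in $\mathcal C_TH^s\cap L^2_TH^{s+1}$, which persists as long as its $H^s$ norm is bounded. Consider such a solution on $[0,T]$, with $\|(u_0,B_0)\|_\ee\le M$. Set $T_*=\min(T,1)$ and
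\begin{gather*}
\cE_j=\|(\sqrt\ee u,B)\|_{L^\infty_TH^j}+\|\n(\sqrt\ee u,B)\|_{L^2_TH^j},\qquad G=\|\n(\sqrt\ee u,B)\|_{L^2_TH^{s-1}},\\
X=\|u\|_{L^2_TW^{k,\infty}},\qquad Y_a=\sup_{\ell\ne0}\sqrt\ee\,|\ee\ell|^{-a}\big(\|\delta_\ell u\|_{L^\infty_TL^2}+\|\n\delta_\ell u\|_{L^2_TL^2}\big),\\
n=M+\cE_{s-1}+Y_{\sigma/2},\qquad N=M+\cE_s+Y_\sigma.
\end{gather*}
The energy equality gives $\cE_0\les M$. By interpolation and the induction equation,
\begin{equation}\label{basic}
\begin{gathered}
\cE_{s-1}\les M^{\frac1s}\cE_s^{1-\frac1s},\qquad G\le n\les N,\qquad G\les T_*^{1/2}\cE_s,\\
\Theta\overset{def}{=}\|\p_tB\|_{L^2_TH^{k-1}}\les G+X\cE_{s-1}.
\end{gathered}
\end{equation}

\begin{prop}\label{PropAp}
There exist $\theta\in\,]0,\frac12]$ and $p\ge1$ such that, uniformly in $T$ and $\ee$,
\begin{align}
X&\les T_*^\theta(M+n^2+n^4),\label{A}\\
Y_\sigma&\les e^{CX^2}(M+\cE_{s-1}^2),\label{B}\\
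\cE_s&\les M+M^2\cE_{s-1}+(G+X+\sqrt\ee\,\cE_s)\,n(1+n)^p.\label{C}
\end{align}
\end{prop}
The first two estimates are proved in the appendix. We use \eqref{A} in the proof of \eqref{C}, which occupies Sections \ref{SecCubic} to \ref{SecEnd}.

\subsection{Proof of Theorem \ref{ThEx}}

Suppose that
\begin{equation}\label{boot}
X\le1\qquad\text{and}\qquad(G+X+\sqrt\ee\,\cE_s)\,n(1+n)^p\le M.
\end{equation}
Then \eqref{C}, \eqref{basic} and Young's inequality give $\cE_s\les M+M^{2s+1}$. With \eqref{B} we get $N\le K\overset{def}{=}C_1(M+M^{4s+2})$. We take $C_1$ so large that $N\le K$ also holds at $T=0$.

Conversely, if $N\le2K$, then \eqref{A} and \eqref{basic} give
$$
G+X+\sqrt\ee\,\cE_s\les(T_*^\theta+\sqrt\ee)K(1+K)^3.
$$
So \eqref{boot} holds if $T$ and $\ee$ are small in terms of $M$. It also holds for all $T$ and all $\ee\le1$ if $M$ is small, since its left-hand sides are then $O(M)$ and $O(M^2)$.

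For fixed $\ee$, $N$ is continuous in $T$, because $\|\delta_\ell f\|_{L^2}\les|\ell|^\sigma\|f\|_{H^1}$. In both cases the continuity argument therefore gives existence and $N\le K$. The bound on $X$ follows from \eqref{A}. $\blacksquare$

\subsection{The cubic terms}\label{SecCubic}

From now on $p$ may increase from line to line, and we write
$$
Q=n(1+n)^p,\qquad\cR=(G+X+\sqrt\ee\,\cE_s)\,Q\,\cE_s.
$$
We build $\rho,m,\cH$ from $B$. By \eqref{A}, \eqref{basic} and \eqref{W1},
\begin{equation}\label{mm}
X+\Theta+\fm\les Q,\qquad\fm\les M^2+GQ.
\end{equation}
Fix $\chi\in\mathcal C_c^\infty(\R^2;[0,1])$ equal to $1$ on the unit disc, and let $\Pi=1-\chi(D_h)$. This operator commutes with $\rho$ and $\cH$. Call a multi-index $\alpha$ horizontal if $\alpha_3=0$. The local smoothing norm is
$$
S^2=\sum_{\alpha\text{ horizontal},\ |\alpha|=s-2}\|\rho\,\n_h\Pi^{1/2}\p^\alpha u\|^2_{L^2_TL^2}.
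$$
By Plancherel's formula in $x_h$, $\|\rho\,\Pi\p^\alpha u\|_{L^2_TL^2}\les S$ for all horizontal $\alpha$ with $|\alpha|\le s-1$.

We shall meet integrals of products of components of $\p^\alpha u$, $\p^\beta B$ and $\p^\gamma B$, possibly multiplied by $m$ or $m'$, where $1\le|\beta|,|\gamma|\le s$. If $|\alpha|\le k$, such an integral over $[0,t]\times\R^3$ is bounded by
\begin{equation}\label{low}
C(1+\fm)XG\,\cE_s\les\cR.
\end{equation}
The other cases are covered by the next lemma. A coefficient $A$ is \emph{of type I} if it is a component of $\p^\beta B$ with $1\le|\beta|\le\frac{s+1}2$. It is \emph{of type II} if it is the product of such a component by $m$ or $m'$, or a component of $m'B$ or $m''B$.

\begin{lem}\label{LemCubic}
Let $t\le T$, $|\alpha|\le s$, $1\le|\gamma|\le s$, and $I=\int_0^t\int\p^\alpha u_i\,A\,\p^\gamma B_l$. If $A$ is of type I, then $|I|\les S\cE_s+\cR$. If $A$ is of type II and $|\alpha|\le s-1$, then $|I|\les QSG+\cR$.
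\end{lem}
\textbf{Proof:} note that $\frac{s+1}2+1\le k-3$. By \eqref{W2} and \eqref{mm}, we have $|A|+|\n A|\les\rho$ for type I, and $|A|\les Q\rho$ for type II. In both cases
$$
\|A\|_{L^\infty_T(L^2\cap W^{1,\infty})}+\|\p_tA\|_{L^2_TL^\infty}\les Q.
$$

\emph{Case 1: $\alpha$ is horizontal.} The part $\chi(D_h)\p^\alpha u$ is bounded by $CX$ in $L^2_TL^\infty$, so it contributes $XQG\les\cR$. If $|\alpha|\le s-1$, the part $\Pi\p^\alpha u$ contributes $S\|A/\rho\|_{L^\infty}G$. If $|\alpha|=s$ and $A$ is of type I, we first integrate by parts once and get $S\cE_s$.

\emph{Case 2: $\p^\alpha=\p^{\alpha'}\p_3$.} Let $z=\p^{\alpha'}(\curl u)_i$ and $\Psi=A\p^\gamma B_l$. We replace $\p_3u$ using \eqref{vort} and integrate by parts:
$$
I=-\ee\big[\la z,\Psi\ra\big]_0^t+\ee\int_0^t\la z,\p_t\Psi\ra-\ee\nu\int_0^t\la\n z,\n\Psi\ra+\int_0^t\la\p^{\alpha'}\curl(F-\ee u\cdot\n u)_i,\Psi\ra.
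$$
We have $\sqrt\ee(\|z\|_{L^\infty_TL^2}+\|z\|_{L^2_TH^1})\les\cE_s$. So the first term, the third term, and the part of the second term with $\p_tA$ are bounded by $C\sqrt\ee\,Q\cE_s^2$. The tame product estimate gives
$$
\|\p_tB\|_{L^2_TH^{s-1}}\les\cE_s+\ee^{-1/2}nG,\qquad\|F-\ee u\cdot\n u\|_{L^2_TH^s}\les n\cE_s.
$$
Thus the rest of the second term is at most $C\ee\|Az\|_{L^2_TH^1}\|\p_tB\|_{L^2_TH^{s-1}}\les\sqrt\ee\,Q\cE_s^2+QG\cE_s$. The last term is at most $Cn\cE_sQG$. Hence $|I|\les\cR$. $\blacksquare$

\subsection{Local smoothing}

\begin{prop}\label{PropS}
We have $S^2\les M^2\cE_{s-1}\cE_s+\cR$.
\end{prop}
\textbf{Proof:} let $\p$ be a horizontal derivative of order $s-2$. Set $w=\p u$, $\omega=\curl w$ and $j=\curl\p B$. Then
$$
\ee(\p_t\omega-\nu\D\omega)+\p_3w=\curl\p(F-\ee u\cdot\n u),\qquad\p_tj-\nu'\D j=\curl\p(B\cdot\n u-u\cdot\n B).
$$
We multiply these equations by $\cH\Pi\omega$ and $\cH j$ respectively, and add:
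\begin{equation}\label{hel}
\frac12\frac d{dt}\big(\ee\la\cH\Pi\omega,\omega\ra+\la\cH j,j\ra\big)=-\la\p_3w,\cH\Pi\omega\ra+I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{gather*}
I_1=\ee\nu\la\D\omega,\cH\Pi\omega\ra+\nu'\la\D j,\cH j\ra,\qquad I_2=-\ee\la\curl\p(u\cdot\n u),\cH\Pi\omega\ra,\\
I_3=-\la\curl\p F,\cH\chi(D_h)\omega\ra,\qquad I_4=\la\curl\p F,\cH\omega\ra+\la\curl\p(B\cdot\n u-u\cdot\n B),\cH j\ra.
\end{gather*}
Apply \eqref{W4} to $\Pi^{1/2}w$, whose horizontal frequencies satisfy $|\xi|\ge1$. As $|m'''|\le\frac12\rho^2$,
$$
-\la\p_3w,\cH\Pi\omega\ra\ge\tfrac34\|\rho\,\n_h\Pi^{1/2}w\|^2_{L^2}.
$$
We integrate \eqref{hel} over $[0,T]$. By \eqref{mm}, the boundary terms are bounded by $C\fm\cE_{s-1}\cE_s\les M^2\cE_{s-1}\cE_s+\cR$.

The term $I_1$ contributes $\fm G\cE_s$. Since $\|\n^s(u\otimes u)\|_{L^2}\les\|u\|_{L^\infty}\|\n^su\|_{L^2}$, the term $I_2$ contributes $\fm XG\cE_s$. For $I_3$ we use $\|\curl\p F\|_{L^2_TL^1}\les nG$ and $\|\cH\chi(D_h)\omega\|_{L^2_TL^\infty}\les\fm X$. All three are bounded by $C\cR$.

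For $I_4$, write $\curl\p F=B\cdot\n j+f$ and $\curl\p(B\cdot\n u-u\cdot\n B)=B\cdot\n\omega+g$. Then $f$ is a sum of products $\p^\beta B\,\p^\gamma B$ with $|\beta|+|\gamma|=s$ and $|\beta|,|\gamma|\ge1$. Likewise $g$ is a sum of products $\p^\alpha u\,\p^\beta B$ with $|\alpha|+|\beta|=s$ and $|\beta|\ge1$. Since $\cH$ is symmetric and $B\cdot\n$ is skew-symmetric, the highest order terms cancel:
$$
I_4=\la[\cH,B\cdot\n]j+\cH f,\omega\ra+\la g,\cH j\ra.
$$
By \eqref{W3}, each term now has at most $s-1$ derivatives on $u$, and at most $s$ on each factor $B$. Those with at most $k$ derivatives on $u$ are covered by \eqref{low}. In all the others, the less differentiated factor $B$ and its weight form a coefficient of type II. Lemma \ref{LemCubic} gives
$$
S^2\les M^2\cE_{s-1}\cE_s+QSG+\cR.
$$
We conclude by Young's inequality, as $Q^2G^2\les\cR$. $\blacksquare$

\subsection{End of the proof of Proposition \ref{PropAp}}\label{SecEnd}

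For $|\alpha|\le s$, the energy estimate for \eqref{S} reads
\begin{multline*}
\frac12\frac d{dt}\|\p^\alpha(\sqrt\ee u,B)\|_{L^2}^2+\ee\nu\|\n\p^\alpha u\|^2_{L^2}+\nu'\|\n\p^\alpha B\|_{L^2}^2=-\ee\la[\p^\alpha,u\cdot\n]u,\p^\alpha u\ra\\
+\la[\p^\alpha,B\cdot\n]B,\p^\alpha u\ra+\la[\p^\alpha,B\cdot\n]u-[\p^\alpha,u\cdot\n]B,\p^\alpha B\ra.
\end{multline*}
The first term on the right is bounded by $C\ee\|\n u\|_{L^\infty}\|\n u\|_{H^{s-1}}^2$, and contributes $XG\cE_s\les\cR$.

The other terms are cubic, with between $1$ and $s$ derivatives on each factor. If $u$ carries at most $k$ derivatives, we use \eqref{low}. Otherwise one factor $B$ carries at most $\max(\frac{s+1}2,s-k)=\frac{s+1}2$ derivatives, so it is of type I. Therefore $\cE_s^2\les M^2+S\cE_s+\cR$. By Young's inequality and Proposition \ref{PropS},
$$
\cE_s^2\les M^2+M^2\cE_{s-1}\cE_s+\cR,
$$
which gives \eqref{C}. $\blacksquare$

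\section{Convergence}

\subsection{Passing to the limit}

Let $\n_\ee=(\p_1,\p_2,\ee\p_Z)$, and let $\curl_\ee$, $\dv_\ee$, $\D_\ee$, $\bP_\ee$ be the associated operators. We write $N_\ee(T)$ and $n_\ee(T)$ for the quantities of Section 3.

\begin{prop}\label{PropCV}
Let $T<\infty$. Assume that $N_\ee(T)$ stays bounded as $\ee\to0$, and that $(B_\ee,V_\ee)(0)\to(B_0,V_0)$ in $L^2$. Then \eqref{L} has a regular solution on $[0,T]$ with data $(B_0,V_0)$, and the convergences of Theorem \ref{ThCV} hold. Moreover $B_\ee\to B$ in $L^2_TH^s$ and $\n_\ee V_\ee\to(\n_hV,0)$ in $L^2_TL^2$.
\end{prop}
\textbf{Proof:} by Proposition \ref{PropUniq} we may argue along subsequences. By \eqref{A}, $X$ is bounded, so $u_\ee$ has a weak-$*$ limit $U$ in $L^2_TW^{k,\infty}$.

\emph{The magnetic field.} The family $B_\ee$ is bounded in $L^\infty_TH^s\cap L^2_TH^{s+1}$, and $\p_tB_\ee$ is bounded in $L^2_TL^2$. Let $\phi_R=\phi(x/R)$ with $R\geq1$, where $\phi$ is smooth, vanishes near $0$ and equals $1$ outside a ball. Then
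$$
\frac d{dt}\|\phi_RB_\ee\|_{L^2}^2\les\|\n u_\ee\|_{L^\infty}\|\phi_RB_\ee\|_{L^2}^2+R^{-1}(1+\|u_\ee\|_{L^\infty})\|B_\ee\|_{L^2}^2.
$$
So the tails of $B_\ee$ are uniformly small. By the Ascoli theorem and interpolation, $B_\ee\to B$ in $\mathcal C_TH^{s-1}\cap L^2_TH^s$. Hence $F_\ee\to F$ in $\mathcal C_TW^{1,1}$, and the first equation of \eqref{L} holds.

\emph{The columns.} Equation \eqref{vort} becomes
\begin{equation}\label{Veps}
\curl_\ee\big(\p_tV_\ee+\dv_\ee(V_\ee\otimes V_\ee)-\nu\D_\ee V_\ee\big)+\p_ZV_\ee=\ee^{-1}(\curl F_\ee)(t,x_h,Z/\ee).
\end{equation}
The right-hand side is bounded in $L^\infty_TL^1$ and tends to $\delta_{Z=0}\int\curl F\,dx_3$.

Let $\mathcal P$ be a smooth Fourier cut-off with compact support away from $\{\xi_h=0\}$. On this support $\curl_\ee$ is uniformly invertible on $\dv_\ee$-free fields. As $\mathcal P$ maps $L^1$ to $L^2$, $\p_t\mathcal PV_\ee$ is bounded in $L^\infty_TL^2$. So $\mathcal PV_\ee$ is relatively compact in $\mathcal C_TL^2_{loc}$.

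For a suitable $\mathcal P$, the remainder is uniformly small in $L^\infty_TL^2_{loc}$. Indeed, high horizontal frequencies are controlled by $\cE_s$, high vertical frequencies by $\|\delta_\ell V_\ee\|_{L^2}\le|\ell|^\sigma Y_\sigma$, and low horizontal frequencies by Bernstein's inequality in $L^2_ZL^\infty_{x_h}$. Thus $V_\ee\to V$ in $\mathcal C_TL^2_{loc}$. Passing to the limit in \eqref{Veps} and in $\dv_\ee V_\ee=0$ gives the equations for $V$. The bounds required of a regular solution follow by lower semicontinuity.

\emph{The matching condition.} For a test field $\phi\in\mathcal C_c^\infty(]0,T[\times\R^2)$, set
$$
g_\ee(x_3)=\iint\Big(u_\ee-\int_{-\infty}^{x_3}\curl F_\ee\,dy\Big)\cdot\phi\,dx_hdt.
$$
These functions are uniformly bounded. By \eqref{vort}, after moving $\p_t$ onto $\phi$, we have $|g_\ee'|\le C_\phi\,\ee(X+X^2)$. So a subsequence of $Z\mapsto g_\ee(Z/\ee)$ converges locally uniformly to a continuous function $g$.

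For a.e. $Z<0$ we find $g(Z)=\iint V(Z)\cdot\phi$. For bounded $x_3$ we find $g(0)=\iint(U-\int_{-\infty}^{x_3}\curl F)\cdot\phi$. Letting $Z\to0^-$ gives the second equation of \eqref{L}.

\emph{Strong convergence.} The energy equality for \eqref{S} is \eqref{energy} with $(B_\ee,V_\ee,\n_\ee)$ in place of $(B,V,\n_h)$. The right-hand sides converge, and each term on the left is weakly lower semicontinuous. So each term converges. Taking $t=T$ gives $\n_\ee V_\ee\to(\n_hV,0)$ in $L^2_TL^2$. Taking any times $t_\ee\to t$ then gives $V_\ee(t_\ee)\to V(t)$ in $L^2$, which is the uniform convergence. $\blacksquare$

\subsection{Proof of Theorem \ref{ThLim}}

Let $\varphi\in\mathcal C_c^\infty(\R)$ equal $1$ near $0$. Take $B_\ee(0)=B_0$ and $V_\ee(0)=\bP_\ee\varphi(\ee D_Z)V_0$. Then $\|(u_\ee,B_\ee)(0)\|_\ee\les\|(B_0,V_0)\|_0$, and $V_\ee(0)\to V_0$ in $L^2$ by dominated convergence in Fourier variables. The proof of Theorem \ref{ThEx} bounds $N_\ee(T)$ for some $T>0$, and for every $T$ if the data are small. Proposition \ref{PropCV} gives existence. Proposition \ref{PropUniq} gives \eqref{energy} and uniqueness, hence the maximal solution. $\blacksquare$

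\subsection{Proof of Theorem \ref{ThCV}}

Fix $T<T^*$. Call $T'\le T$ \emph{good} if the solutions exist on $[0,T']$ for small $\ee$ and $\limsup N_\ee(T')<\infty$. The time $\min(T,T_M)$ is good. By Proposition \ref{PropCV}, it suffices to show that $T$ is good.

Let $T'$ be good. We interpolate the convergences of Proposition \ref{PropCV} with the bound on $N_\ee(T')$. This gives
$$
\la D_h\ra^{s-1}(V_\ee-V)\to0\ \text{ in }L^\infty_{T'}L^2,\qquad\la D_h\ra^s(V_\ee-V)\to0\ \text{ in }L^2_{T'}L^2.
$$
It also shows that $V_\ee-V$ and $\n_\ee V_\ee-(\n_hV,0)$ tend to zero in the seminorms that define $Y_{\sigma/2}$. Moreover $\||\ee D_Z|^{\sigma/2}V_\ee\|_{L^\infty_{T'} L^2}\les\ee^{\sigma/2}N_\ee(T')$. So, by interpolation again, $(\ee\p_Z)^jV_\ee\to0$ in $L^\infty_{T'}L^2$ for $1\le j\le s-1$, and in $L^2_{T'}L^2$ for $j=s$.

Hence $\limsup n_\ee(T')\le n_*$, where $n_*$ depends only on $M$ and on the norms of the limit solution on $[0,T]$. Now \eqref{A} bounds $X$ in terms of $n_*$. In \eqref{C} we have $G\le n$, and the term $\sqrt\ee\,\cE_s\,n(1+n)^p$ can be absorbed for small $\ee$. So \eqref{C} and \eqref{B} give $\limsup N_\ee(T')\le K_*$, with $K_*$ independent of $T'$.

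Restarting Theorem \ref{ThEx} at time $T'$ shows that $\min(T,T'+\tau)$ is good, where $\tau>0$ depends only on $K_*$. We reach $T$ in finitely many steps. $\blacksquare$

\subsection{Proof of Corollary \ref{Cor}}

In the first case $X\les M$. The $L^2$ estimate for the induction equation gives $\|b\|_{L^\infty L^2}\les e^{CX^2}\|b_0\|_{L^2}$. Then $\|b-e^{\nu't\D}b_0\|_{L^\infty L^2}\les\|u\otimes b\|_{L^2L^2}\les M\|b_0\|_{L^2}$.

In the second case $V_0=0$, and the two limits are $\|V\|_{L^\infty_TL^2}$ and $\|B-e^{\nu't\D}B_0\|_{L^\infty_TL^2}$. If the second one vanishes, so does the first, by \eqref{energy} and the energy equality for the heat equation. If $V=0$ on $[0,T]$, the last equation of \eqref{L} gives $\int\curl F\,dx_3=0$ on $[0,T]$. By continuity this holds at $t=0$, contrary to the assumption. $\blacksquare$

\section{Appendix}

\subsection{Strichartz estimates}

Let $R=\bP(\cdot\wedge e_3)$ and $L=\nu\D-R/\ee$. On divergence-free fields $\curl R=\p_3$. Therefore
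$$
e^{-\tau R}\bP=\sum_\pm e^{\mp i\tau D_3/|D|}\,\tfrac12\big(\bP\pm|D|^{-1}\curl\big).
$$
We use the dispersive estimate of Koh, Lee and Takada \cite{KLT}: for $\psi\in\mathcal C_c^\infty(\R^3\setminus\{0\})$,
\begin{equation}\label{KLT}
\sup_{x}\Big|\int e^{ix\cdot\xi+i\tau\xi_3/|\xi|}\psi(\xi)\,d\xi\Big|\le\frac{C_\psi}{1+|\tau|}.
\end{equation}
Applied directly to \eqref{S}, this rate loses a factor $|\ln\ee|$. We remove the loss by using a little regularity in $Z$ and in $t$.

Let $\varphi\in\mathcal C_c^\infty(]-2,2[)$ be even and equal to $1$ on $[-1,1]$. For $\mu\in\{1,2,4,\dots\}$, set $\Sigma_\mu=\varphi(D_3/\ee\mu)$, $\Gamma_1=\Sigma_1$, and $\Gamma_\mu=\Sigma_\mu-\Sigma_{\mu/2}$ if $\mu\geq2$. Let
$$
\kappa_\mu(t)=(1+t)^{-1}\min(\mu,t^{-1}),\qquad\eta=\frac\sigma{4(s-1)}.
$$
Then $\|\kappa_\mu\|_{L^1(0,T)}\les(\mu T_*)^\eta$.

\begin{lem}\label{LemDisp}
We have
\begin{align}
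\|e^{tL}\bP f\|_{W^{k,\infty}}&\les\ee\,t^{-1}(1+t)^{-1}\|f\|_{W^{k+4,1}},\label{D1}\\
\|e^{tL}\bP\Gamma_\mu f\|_{W^{k,\infty}}&\les\ee\,\kappa_\mu(t)\|\Gamma_\mu f\|_{W^{k+4,1}},\label{D2}\\
\|e^{tL}\bP\Gamma_\mu f\|_{L^2_TW^{k,\infty}}&\les\sqrt\ee\,(\mu T_*)^{\eta/2}\|\Gamma_\mu f\|_{H^{k+2}}.\label{D3}
\end{align}
\end{lem}
\textbf{Proof:} let $\dot\D_j$ be the usual dyadic blocks, and let $t'\ge|t|$. By \eqref{KLT} and scaling, the kernel of $\dot\D_je^{\nu t'\D}e^{-tR/\ee}\bP$ is bounded by $Ce^{-c4^j|t|}2^{3j}\ee/|t|$. This bound persists after composition with $\Sigma_{2\mu}$ or $\Sigma_{2\mu}^2$. In that case the volume of the Fourier support also gives the bound $Ce^{-c4^j|t|}2^{2j}\ee\mu$. Summing over $j$ and using $\Gamma_\mu=\Sigma_{2\mu}\Gamma_\mu$ proves \eqref{D1} and \eqref{D2}.

For \eqref{D3} we use the $TT^*$ method, as in \cite{CDGG}. Let $\mathcal T=\p^\alpha(1-\D)^{-(k+2)/2}e^{tL}\bP\Sigma_{2\mu}$ with $|\alpha|\le k$. By the same summation, the kernel of $\mathcal T\mathcal T^*$ at times $(t_1,t_2)$ maps $L^1$ to $L^\infty$ with norm at most $C\ee\kappa_\mu(|t_1-t_2|)$. Young's inequality in time concludes. $\blacksquare$

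The next lemma describes the response to a steady force. Let $\cK=(\p_3+\ee)^{-1}$, the convolution in $x_3$ with $\mathbf 1_{x_3>0}e^{-\ee x_3}$.

\begin{lem}
We have
\begin{gather}
\ee^{-1}\bP f=-L\curl\cK f+\nu\D\curl\cK f+\bP\cK f,\label{K1}\\
\Big\|\ee^{-1}\int_0^1e^{\tau L}\bP f\,d\tau\Big\|_{W^{k,\infty}}\les\|f\|_{W^{s-2,1}},\label{K2}\\
\sqrt\ee\,\|\delta_\ell\cK f\|_{L^2}\les|\ee\ell|^\sigma\|f\|_{L^1_{x_3}L^2_{x_h}}.\label{K3}
\end{gather}
\end{lem}
\textbf{Proof:} since $R\curl=\p_3\bP$, we have $R\curl\cK f=\bP f-\ee\bP\cK f$, which is \eqref{K1}. So the function in \eqref{K2} equals
$$
\curl\cK f-e^L\curl\cK f+\int_0^1e^{\tau L}(\nu\D\curl\cK f+\bP\cK f)\,d\tau.
$$
For the first term we use $\|\cK g\|_{L^\infty}\le\|g\|_{L^1_{x_3}L^\infty_{x_h}}\les\|g\|_{W^{2,1}}$. For the others, note that the kernel of $\Gamma_\mu\cK$ has $L^1$ norm $O(1/\ee\mu)$. By \eqref{D2},
$$
\|e^{\tau L}\bP\cK g\|_{W^{k,\infty}}\les\sum_\mu\min\Big(1,\frac1{\mu\tau}\Big)\|g\|_{W^{k+4,1}}\les\ln\Big(2+\frac1\tau\Big)\|g\|_{W^{k+4,1}}.
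$$
As $k+7=s-2$, this proves \eqref{K2}. Finally, the kernel of $\delta_\ell\cK$ has squared $L^2(\R)$ norm at most $C\min(|\ell|,1/\ee)$, which gives \eqref{K3}. $\blacksquare$

\subsection{Proof of \eqref{A}}

Extend $F$ by zero to $t<0$. Duhamel's formula gives $u=u^1+u^2+u^3$, with
$$
u^1=e^{tL}u_0,\qquad u^2=-\int_0^te^{(t-t')L}\bP(u\cdot\n u)\,dt',\qquad u^3=\ee^{-1}\int_0^\infty e^{\tau L}\bP F(t-\tau)\,d\tau.
$$
Interpolating between $L^2$ and $H^{s-1}$, we get
$$
\sqrt\ee\big(\|\delta_\ell u\|_{L^\infty_TH^{s-2}}+\|\n\delta_\ell u\|_{L^2_TH^{s-2}}\big)\les|\ee\ell|^{2\eta}n,\qquad\sqrt\ee\|\delta_\ell u_0\|_{H^{s-2}}\les|\ee\ell|^{2\eta}M.
$$
For $\mu\ge2$ we have $\Gamma_\mu f=\int\ee\mu\,\psi(\ee\mu\ell)\,\delta_\ell f\,d\ell$, with a fixed Schwartz function $\psi$. Using $\|fg\|_{W^{s-2,1}}\les\|f\|_{H^{s-2}}\|g\|_{H^{s-2}}$, we obtain for all $\mu\ge1$
$$
\sqrt\ee\,\|\Gamma_\mu u_0\|_{H^{s-2}}\les\mu^{-2\eta}M,\qquad\ee\,\|\Gamma_\mu(u\cdot\n u)\|_{L^2_TW^{s-2,1}}\les\mu^{-2\eta}n^2.
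$$
We apply \eqref{D3} to $u^1$, and \eqref{D2} with Young's inequality to $u^2$. Summing over $\mu$ gives
$$
\|u^1+u^2\|_{L^2_TW^{k,\infty}}\les T_*^{\eta/2}(M+n^2).
$$

We turn to $u^3$. The norms of $F$ in $L^\infty_TW^{s-2,1}$ and in $L^2_TW^{s-2,1}$ are $O(n^2)$. Hence
\begin{equation}\label{FL2}
\|F\|_{L^2_TW^{s-2,1}}\les T_*^{1/2}n^2.
\end{equation}
For $\tau\le1$ let $B^\tau(t)=B(t)-B(t-\tau)$, defined on $[\tau,T]$. Then
$$
\|B^\tau\|_{L^\infty L^2}+\|\n B^\tau\|_{L^2L^2}\les\tau^{1/2}\Theta\les\tau^{1/2}n(1+X).
$$
By interpolation with $H^{s-1}$, and with $a=\frac1{2(s-1)}$,
$$
\|B^\tau\|_{L^\infty H^{s-2}}+\|\n B^\tau\|_{L^2H^{s-2}}\les\tau^an(1+X)^{1/2}.
$$
This bounds $F(t-\tau)-F(t)$ for $t\ge\tau$, and the interval $[0,\tau]$ contributes $\tau^{1/2}n^2$. Taking the geometric mean with \eqref{FL2}, we get
\begin{equation}\label{Hold}
\|F(\cdot-\tau)-F\|_{L^2_TW^{s-2,1}}\les\tau^{a/2}T_*^{1/4}n^2(1+X)^{1/2}.
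\end{equation}
Now write
$$
\ee u^3(t)=\int_0^1e^{\tau L}\bP F(t)\,d\tau+\int_0^1e^{\tau L}\bP\big(F(t-\tau)-F(t)\big)d\tau+\int_1^\infty e^{\tau L}\bP F(t-\tau)\,d\tau.
$$
We use \eqref{K2} and \eqref{FL2} for the first term, \eqref{D1} and \eqref{Hold} for the second, and \eqref{D1} and \eqref{FL2} for the third. Altogether $X\les T_*^{\eta/2}\big(M+n^2(1+X)^{1/2}\big)$. Young's inequality gives \eqref{A} with $\theta=\eta/2$. $\blacksquare$

\subsection{Proof of \eqref{B}}

Let $w=u-\curl\cK F$. By \eqref{K1},
$$
\p_tw-Lw=-\curl\cK\p_tF+\nu\D\curl\cK F+\bP\dv\big(\cK(B\otimes B)-u\otimes u\big).
$$
Each term on the right is a first order derivative of a function that we now estimate. Let $\mathcal Z=L^1_{x_3}L^2_{x_h}$. We have $\|fg\|_{\mathcal Z}\les\|f\|_{L^2}\|g\|_{H^2}$, and $\|B\otimes B\|_{\mathcal Z}\les\|B\|_{L^2}\|\n B\|_{L^2}$ by Ladyzhenskaya's inequality. With \eqref{basic}, this gives
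$$
\|\n F\|_{L^\infty_T\mathcal Z}\les\cE_{s-1}^2,\qquad\|(\p_tF,\n^2F,B\otimes B)\|_{L^2_T\mathcal Z}\les(1+X)\cE_{s-1}^2.
$$
Moreover
$$
\|\delta_\ell(u\otimes u)\|_{L^2}\le2\|u\|_{L^\infty}\big(\|\delta_\ell w\|_{L^2}+\|\delta_\ell\curl\cK F\|_{L^2}\big).
$$
As $R$ is skew-symmetric, the $L^2$ estimate for $\delta_\ell w$, together with \eqref{K3} and the Gronwall lemma, yields
$$
\sqrt\ee\big(\|\delta_\ell w\|_{L^\infty_TL^2}+\|\n\delta_\ell w\|_{L^2_TL^2}\big)\les|\ee\ell|^\sigma e^{CX^2}(M+\cE_{s-1}^2).
$$
By \eqref{K3}, $\curl\cK F$ satisfies the same bound. This proves \eqref{B}. $\blacksquare$

\end{document}
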